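\documentclass{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{a4}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\K{{\mathbb K}}
\def\PP{{\mathbb P}}
\def\OO{{\cal O}}
\def\KK{{\cal K}}
\def\EE{{\cal E}}
\def\FF{{\cal F}}
\def\M{\mathfrak{m}}
\def\bt{\bar\tau}
\def\bd{\bar\delta}
\def\hT{\widehat T}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\newenvironment{proof}
 {\begin{trivlist} \item[\hskip \labelsep {\bf Proof.}]}
 {\hfill$\Box$\end{trivlist}}
\newenvironment{lproof}[1]
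 {\begin{trivlist} \item[\hskip \labelsep {\bf Proof (#1).}]}
 {\hfill$\Box$\end{trivlist}}

\begin{document}
\renewcommand{\theenumi}{(\roman{enumi})}
\renewcommand{\labelenumi}{\theenumi}

\title{Determinacy of generic maps and the fibres of generic projections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The codimension of the set of $s$-jets of maps from $n$-space to $p$-space that are not sufficient for contact equivalence is found for all $n$, $p$ and $s$. It equals that of the corank $1$ stable singularity $A_s$. Thus, in every dimension, the singularities occurring in generic families of maps need jets of no higher order than the corank $1$ stable ones. The method is applied to prove the conjecture of Beheshti and Eisenbud that every fibre of a generic projection of a smooth projective $n$-fold to $\PP^{n+c}$ has regularity at most $n/c+1$.
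\end{abstract}

\section{Introduction}
In his papers on the stability of mappings \cite{mather} Mather showed that a stable singularity is governed by a jet of small order. Let $\K$ be $\R$ or $\C$ and let $f:(\K^n,0)\to(\K^p,0)$ be a stable germ. Then the extended contact codimension $\tau$ of $f$ is at most $p$, and so $f$ is determined up to contact equivalence by its $(p+1)$-jet. If $p=n+c$ with $c>0$, the same count shows that the fibres of a stable map have length at most $n/c+1$.

The basic examples are the corank $1$ stable maps of Morin \cite{morin}. For $p=n+1$ these are the cross caps $\varphi_k:(\K^{2k-2},0)\to(\K^{2k-1},0)$,
\[
\varphi_k(u,v,y)=\Big(u,\ v,\ y^k+\sum_{i=1}^{k-2}u_iy^i,\ \sum_{i=1}^{k-1}v_iy^i\Big),
\]
and their trivial unfoldings. Houston and Littlestone \cite{hl} found the vector fields liftable over $\varphi_k$ and used them to study the singularities of generic one-parameter families. The question behind such work is how complicated the singularities of a generic map, or a generic family, can be.

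Once the dimension is large and the corank unrestricted, little is known. Stable maps are no longer dense (for $p=n+1$ this happens from $n=15$ on), moduli appear, and the bounds on $\tau$ and on the length fail badly. As Lazarsfeld observed \cite[Section~7.2]{pag}, a generic map from dimension $n$ to dimension $n+1$ can have a fibre whose length is exponential in $\sqrt n$.

The general result that survives is Tougeron's theorem \cite{tougeron,wall}: the codimension of the set of non-sufficient $s$-jets tends to infinity with $s$. This is one of the foundations of the topological stability theorem. For $n=p$ there are effective bounds on the lengths that occur in generic families \cite{gk,pukhlikov}. By Lazarsfeld's observation, however, no bound on the length or on $\tau$ can be polynomial in $n$.

The same difficulty arises for a generic linear projection of a smooth projective $n$-fold to $\PP^{n+c}$. Mather \cite{mathergp} proved that a fibre has at most $n/c+1$ distinct points. Beheshti and Eisenbud \cite{be} bounded a finer invariant by $n/c+1$. Their invariant agrees with the length for certain fibres, such as local complete intersections. They conjectured that the Castelnuovo--Mumford regularity of {\em every} fibre is at most $n/c+1$; see also \cite{eh}.

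In this paper we prove that Mather's bounds hold for generic maps in all dimensions once the relevant modules are replaced by their integral closures, and that this replacement costs nothing in the order of determinacy. There are two main consequences.
\begin{enumerate}
\item The set of $s$-jets that are not sufficient for contact equivalence has codimension exactly $s(p-n+1)$ if $n\le p$, and $s+n-p$ if $n\ge p$ (Theorem~\ref{thm:main}). These are the codimensions of Morin's singularities $A_s$. For example, every germ of a generic map from dimension $2k-2$ to dimension $2k-1$ is $k$-determined, just as $\varphi_k$ is. Likewise every germ in a generic $q$-parameter family of functions is $(q+2)$-determined.
\item The conjecture of Beheshti and Eisenbud is true (Theorem~\ref{thm:be}).
\end{enumerate}

The proof has two parts. In the presence of moduli a vector field on the parameter space of a family need not lift to one that trivializes the family. It does lift at the general point of each exceptional divisor of a resolution, and this puts the derivative of the family in the integral closure of the contact tangent space. This part is a version of Teissier's idealistic Bertini theorem \cite{teissier}, in the language of modules used by Gaffney \cite{gaffney}. The second part is a Nullstellensatz, Theorem~\ref{thm:null}, which we have not seen elsewhere: if the {\em integral closure} of a submodule of a free module has colength $\ell$, then the submodule itself contains everything of order $\ell$. It belongs to the family of Brian\c con--Skoda theorems \cite{bs}, and one step of its proof is the Koszul complex argument of \cite{lipman} and \cite[Section~9.6]{pag}.

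Section~\ref{sec:defs} fixes notation and records the results we quote. The theorems on germs and generic families are in Section~\ref{sec:main}, and the three estimates on which they rest are proved in Section~\ref{sec:proofs}. Section~\ref{sec:appl} treats generic projections.

\section{Definitions and standard results}
\label{sec:defs}
For the singularity theory used here see \cite{wall}. Germs are holomorphic unless we say otherwise; the passage to real smooth germs is explained in Remark~\ref{rem:real}.

Let $\OO_n$ be the ring of function germs on $(\C^n,0)$, with maximal ideal $\M$, and let $\theta_n$ be the module of vector fields. For $f:(\C^n,0)\to(\C^p,0)$ let $\theta(f)\cong\OO_n^p$ be the module of vector fields along $f$, let $tf(\eta)=df\circ\eta$, and let $I(f)=\langle f_1,\dots,f_p\rangle$. The contact tangent spaces are
\[
T\KK f=tf(\M\theta_n)+I(f)\theta(f),\qquad T\KK_ef=tf(\theta_n)+I(f)\theta(f).
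\]
Put $\delta(f)=\dim\OO_n/I(f)$ and $\tau(f)=\dim\theta(f)/T\KK_ef$. Then $\tau(f)$ is finite if and only if $f$ is a submersion at all points of $f^{-1}(0)\setminus\{0\}$ near $0$. For $n\le p$ this is equivalent to the finiteness of $\delta(f)$.

\begin{definition}
Germs $f$ and $g$ are {\em contact equivalent} if $g=U\cdot(f\circ\phi)$ for a diffeomorphism germ $\phi$ and an invertible matrix $U$ of function germs. The germ $f$ is {\em $s$-determined}, and its $s$-jet is {\em sufficient}, if all germs with that $s$-jet are contact equivalent to $f$. If one can always take $U$ to be the identity, $f$ is {\em right $s$-determined}.
\end{definition}

We identify the jet space $J^s(n,p)$ with the space of polynomial maps of degree at most $s$ without constant term. The codimension of a subset means that of its Zariski closure.

\begin{theorem}[{\cite{mather}, \cite[Theorem~1.2]{wall}}]
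\label{thm:criterion}
If $\M^s\theta(f)\subseteq T\KK f$, then $f$ is $s$-determined. If $p=1$ and $\M^s\subseteq tf(\M\theta_n)$, then $f$ is right $s$-determined. The same holds for real smooth germs.
\end{theorem}
By Nakayama's Lemma both hypotheses depend only on the $s$-jet of $f$.

An {\em arc} is a germ $\gamma:(\C,0)\to(\C^n,0)$, with parameter $z$. For a submodule $M\subseteq\OO_n^p$ let $\gamma^*M\subseteq\OO_1^p$ be the submodule generated by the $h\circ\gamma$ with $h\in M$.

\begin{definition}[\cite{gaffney}]
The {\em integral closure} $\overline M$ of $M$ is the module of all $h\in\OO_n^p$ such that $h\circ\gamma\in\gamma^*M$ for every arc $\gamma$.
\end{definition}
For $p=1$ this is the usual integral closure of an ideal. Putting $\gamma^*M$ in Smith normal form, one sees that $h\in\overline M$ if and only if
\begin{equation}
\label{eq:arc}
\ord\,\xi\cdot(h\circ\gamma)\ \ge\ \min_{g\in M}\ \ord\,\xi\cdot(g\circ\gamma)
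\end{equation}
for every arc $\gamma$ and every $\xi\in\OO_1^p$ with $\xi(0)\ne0$. We regard $(\gamma,\xi)$ as an arc in $\C^n\times\PP^{p-1}$.

The following two numbers will take the place of $\delta$ and $\tau$.
\begin{definition}
Put $\hT f=tf(\theta_n)+\overline{T\KK f}$, and
\[
\bd(f)=\dim\frac{\OO_n}{\ \overline{I(f)}\ },\qquad \bt(f)=\dim\frac{\theta(f)}{\hT f}.
\]
\end{definition}
Both are contact invariants. Indeed, if $g=U\cdot(f\circ\phi)$, then $I(g)=\phi^*I(f)$, and $h\mapsto U\cdot(h\circ\phi)$ carries $T\KK f$ to $T\KK g$ and $T\KK_ef$ to $T\KK_eg$. Note that $\hT f$ is an $\OO_n$-module and that
\begin{equation}
\label{eq:sandwich}
T\KK_ef\subseteq\hT f\subseteq\overline{T\KK_ef}.
\end{equation}

\begin{example}
For the cross cap, $I(\varphi_k)=\langle u,v,y^k\rangle$ is integrally closed, as the arc along the $y$-axis shows. So $\bd=\delta=k$, while $\tau=2k-1$.
\end{example}

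\begin{example}
\label{eg:quadrics}
Let $f$ consist of $k+1$ general quadratic forms in $k$ variables. This local algebra occurs at corank $k$ points of generic maps from dimension $n=k(k+1)$ to dimension $n+1$. The first $k$ forms define an algebra with Hilbert function $\binom kj$, and dividing by the last gives
\[
\delta(f)\ge\sum_j\max\Big\{0,\binom kj-\binom k{j-2}\Big\}=\binom{k+1}{\lfloor (k+1)/2\rfloor}.
\]
This is Lazarsfeld's example. In contrast, $\overline{I(f)}=\M^2$ and $\bd(f)=k+1$.

Similarly, a cubic form in $k$ variables with an isolated critical point has $\tau=2^k$. Here $\overline{T\KK f}=\M^3$, so $\bt=1+k(k+1)/2$.
\end{example}

Besides resolution of singularities and generic smoothness, the proofs in Section~\ref{sec:proofs} use two results. The first is the relative Kawamata--Viehweg vanishing theorem.

\begin{theorem}[{\cite[Theorem~1-2-3]{kmm}}]
\label{thm:kv}
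Let $\rho:Y\to S$ be a surjective projective morphism of complex varieties with $Y$ smooth. Let $B$ be a divisor on $Y$ that is nef on the fibres of $\rho$ and big on the generic fibre. Then $R^i\rho_*\OO(K_Y+B)=0$ for $i>0$. (Bigness is automatic if $\rho$ is birational.)
\end{theorem}

\begin{theorem}[{\cite[Section~A2.6]{eisenbud}}]
\label{thm:en}
Let $n\ge2$ and let $Q$ be the cokernel of a $p\times(n+p-1)$ matrix over $\OO_n$. If $Q$ has finite length, then every element of $\OO_n$ that annihilates $\Sym^{n-1}Q$ annihilates $Q$.
\end{theorem}
To see this, let $\mathfrak f$ be the ideal of maximal minors. The Eagon--Northcott complex resolves $\OO_n/\mathfrak f$, and dualizing its last map gives $\Ext^n(\OO_n/\mathfrak f,\OO_n)\cong\Sym^{n-1}Q$. By duality for modules of finite length the annihilator of this module is $\mathfrak f$, and $\mathfrak fQ=0$ by Cramer's rule.

\section{Main results}
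\label{sec:main}
We begin with three estimates, Theorems~\ref{thm:null}, \ref{thm:compare} and \ref{thm:codim}, whose proofs occupy the next section. From them we deduce the sharp form of Tougeron's theorem.

\begin{theorem}
\label{thm:null}
Let $M\subseteq\OO_n^p$ be a submodule such that $\ell=\dim\OO_n^p/\overline M$ is finite. Then $\M^\ell\OO_n^p\subseteq M$.
\end{theorem}
The exponent is the least possible both for the ideal $\langle x_1^\ell,x_2,\dots,x_n\rangle$ and for $\langle x_1^2,\dots,x_n^2\rangle$. The latter has colength $2^n$, but $\ell=n+1$.

\begin{corollary}
\label{cor:det}
Let $f:(\C^n,0)\to(\C^p,0)$ be a germ.
\begin{enumerate}
\item If $\bd(f)$ is finite, then $\M^{\bd(f)}\subseteq I(f)$ and $f$ is $\bd(f)$-determined.
\item If $\bt(f)$ is finite, then so is $\tau(f)$, and $f$ is $(\bt(f)+1)$-determined. If also $p=1$, then $f$ is right $(\bt(f)+1)$-determined.
\end{enumerate}
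\end{corollary}
\begin{proof}
For (i) apply Theorem~\ref{thm:null} to $I(f)$ and use Theorem~\ref{thm:criterion}. For (ii), Theorem~\ref{thm:null} and (\ref{eq:sandwich}) give $\M^{\bt(f)}\theta(f)\subseteq T\KK_ef$, and $\M\cdot T\KK_ef\subseteq T\KK f$.

If $p=1$, differentiating $f$ along arcs shows that $f$ is in the integral closure of the Jacobian ideal $tf(\theta_n)$. So this ideal has the same integral closure as $T\KK_ef$, and it too contains $\M^{\bt(f)}$.
\end{proof}

\begin{theorem}
\label{thm:compare}
If $n\le p$, then $\bt(f)\ge(p-n+1)\,\bd(f)-1$.
\end{theorem}
Since $\bt\le\tau$, equality holds for the cross caps.

By Corollary~\ref{cor:det} the condition $\bt(f)<t$ depends only on the $t$-jet of $f$, so the next statement makes sense.

\begin{theorem}
\label{thm:codim}
For $t\ge1$ the set of jets with $\bt\ge t$ has codimension at least $t+n-p$ in $J^t(n,p)$.
\end{theorem}
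A single singular contact orbit has codimension $\tau+n-p$. The theorem says that, with $\bt$ in place of $\tau$, this remains a lower bound however many moduli there are.

\begin{remark}
\label{rem:real}
For a real smooth germ define $\bd$ and $\bt$ as the limits of their values on the complexified Taylor polynomials. By Corollary~\ref{cor:det} each of these sequences is eventually constant or tends to infinity. The inclusion $\M^s\subseteq I(f)$ and the hypotheses of Theorem~\ref{thm:criterion} are conditions of linear algebra on a finite jet, so they are unaffected by complexification. Also, the real points of a complex algebraic set of codimension $\kappa$ have real codimension at least $\kappa$. Hence Corollary~\ref{cor:det} and Theorems~\ref{thm:compare} and \ref{thm:codim} hold for real smooth germs.
\end{remark}

\begin{theorem}
\label{thm:main}
Let $\K=\R$ or $\C$ and $s\ge1$. The set of jets in $J^s(n,p)$ that are not sufficient has codimension exactly
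\[
s(p-n+1)\quad\text{if } n\le p,\qquad\qquad s+n-p\quad\text{if } n\ge p.
\]
For $p=1$ the same is true for right equivalence.
\end{theorem}
\begin{proof}
Let $f$ be any germ whose $s$-jet is not sufficient. By Corollary~\ref{cor:det}(ii) we have $\bt(f)\ge s$, and this also holds in the case of right equivalence. For $n\ge p$ the lower bound now follows from Theorem~\ref{thm:codim}.

For $n\le p$, Corollary~\ref{cor:det}(i) gives $\bd(f)\ge s+1$. By Theorem~\ref{thm:compare}, $\bt(f)\ge t$ where $t=(p-n+1)(s+1)-1\ge s$. So the preimage of our set in $J^t(n,p)$ has codimension at least $t+n-p=s(p-n+1)$.

For the opposite inequality take the $s$-jet of
\[
(x_1,\dots,x_{n-1},0,\dots,0)\quad\text{or}\quad(x_1,\dots,x_{p-1},\,x_p^2+\dots+x_{n-1}^2),
\]
according as $n\le p$ or $n>p$. It is not sufficient, because adding $x_n^{s+1}$ to the last component changes $\tau$ from infinite to finite. In the first case a normal space to its contact orbit in $J^s(n,p)$ has as basis $x_n,\dots,x_n^s$ in each of the last $p-n+1$ components. In the second it has as basis $x_p,\dots,x_{n-1},x_n,\dots,x_n^s$ in the last component. So this orbit, which is Morin's class $A_s$, has the stated codimension.
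\end{proof}

In the next two corollaries $N$ and $P$ are smooth manifolds of dimensions $n$ and $p$, and {\em generic} means belonging to a suitable residual set in the Whitney topology. Put
\[
s(q)=\Big\lfloor\frac{n+q}{p-n+1}\Big\rfloor+1\quad\text{if }n\le p,\qquad\qquad s(q)=p+q+1\quad\text{if }n\ge p.
\]

\begin{corollary}
\label{cor:families}
Let $f_u:N\to P$ be a generic smooth family with $q\ge0$ parameters. Then every germ of every $f_u$ is $s(q)$-determined, and for $p=1$ it is right $(q+2)$-determined. Moreover, any distinct points $x_1,\dots,x_m$ in a fibre of $f_u$ satisfy
\[
\sum_{i=1}^m\bt(f_u,x_i)\le p+q.
\]
\end{corollary}
\begin{proof}
The number $s(q)$ is the least $s$ for which the codimension in Theorem~\ref{thm:main} exceeds $n+q$. The first statement therefore follows from Thom's transversality theorem.

For the second we may discard points with $\bt=0$. Fix $t_1,\dots,t_m\ge1$. The tuples $(x_1,\dots,x_m,u)$ form a manifold of dimension $mn+q$. By Theorem~\ref{thm:codim}, the condition that the $x_i$ have the same image and that $\bt(f_u,x_i)\ge t_i$ for all $i$ has codimension at least
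\[
(m-1)p+\sum_i(t_i+n-p)=mn-p+\sum_it_i.
\]
If $\sum t_i>p+q$, a generic family avoids it, by multijet transversality. There are only countably many such conditions.
\end{proof}
The order $s(q)$ cannot be lowered, since a family that meets the class $A_{s(q)-1}$ transversally continues to meet it after perturbation.

There is also a consequence for topological right-left equivalence. We quote the following from the theory of topological stability, see \cite[Chapter~IV]{gwpl} and \cite{dp}. For large $r$ there are a closed contact-invariant algebraic set $W\subset J^r(n,p)$ of codimension greater than $n$ and a contact-invariant Whitney stratification of its complement with this property. If, in a smooth family of germs $f_u$ with $0\le u\le1$, all the $r$-jets at $0$ lie in one stratum and all the jet extensions are transverse to it at $0$, then $f_0$ and $f_1$ are topologically right-left equivalent.

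\begin{corollary}
Every germ of a generic smooth map $N\to P$ is determined up to topological right-left equivalence by its jet of order $s(0)+1$.
\end{corollary}
\begin{proof}
Let $s=s(0)$, take $r>s$, and let $\Sigma\subset J^s(n,p)$ be the Zariski closure of the non-sufficient jets. The jet extensions of a generic map $f$ avoid $W$ and $\Sigma$ and are transverse to the strata. Over the complement of $\Sigma$ each fibre of $J^r(n,p)\to J^s(n,p)$ lies in one contact orbit. So the strata there are preimages of submanifolds of $J^s(n,p)$, and transversality to them at a point depends only on the $(s+1)$-jet. If $g$ has the same $(s+1)$-jet as $f$ at a point, the quoted result applies to $f+u(g-f)$ in local coordinates.
\end{proof}

\section{Proofs of the estimates}
\label{sec:proofs}

\begin{lproof}{of Theorem~\ref{thm:null}}
Put $F=\OO_n^p$. The module $M$ has finite colength. Otherwise there would be a non-constant arc $\gamma$ in the support of $F/M$, and $\gamma^*\overline M=\gamma^*M$ would have rank less than $p$. If $n=1$, then $M=\overline M$ and the theorem follows from Nakayama's Lemma. So assume that $n\ge2$ and put $m=n+p-1$.

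Choose polynomial generators of $M$ that include a power of each coordinate times each basis vector of $F$. Let $S$ be an affine Zariski neighbourhood of $0$ in $\C^n$, and let $\Pi=S\times\PP^{p-1}$, which has dimension $m$. A polynomial vector $h$ gives a section $\xi\cdot h$ of $\OO_\Pi(1)$, where $\xi_1,\dots,\xi_p$ are homogeneous coordinates. Our generators thus define an ideal sheaf on $\Pi$ whose zeros lie over $0\in S$.

Take a projective birational morphism $\mu:\widetilde\Pi\to\Pi$, with $\widetilde\Pi$ smooth, which is an isomorphism over $S\setminus\{0\}$ and under which this ideal becomes $\OO(-D)$ for an effective divisor $D$. Let $H$ be the pull-back of a hyperplane and $R$ the divisor of the Jacobian determinant of $\mu$. Then $K=R-pH$ is a canonical divisor. Put $B=H-D$. The line bundle $\OO(B)$ is generated by the sections coming from the generators of $M$.

\medskip
{\em Step 1. Every polynomial $g\in\M^\ell$ satisfies $\dv(g)+R\ge mD$ on $\widetilde\Pi$.}

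Since $R\ge0$, it is enough to check this along a component $E$ of $D$. Let $a$ be its multiplicity in $D$, and let $b=\min_i\ord_E(x_i)$. Renumber the coordinates so that $\ord_E(x_1)=b$ and $\xi_p$ does not vanish identically on $E$. We work in the chart $\xi_p=1$, and identify a vector $h$ with the function $\xi\cdot h$.

Let $G\subset F$ be the free $\C[x_1]$-module with basis the $m$ functions
\begin{equation}
\label{eq:basis}
1,\ x_2,\dots,x_n,\ \xi_1,\dots,\xi_{p-1}.
\end{equation}
The quotient $G/(G\cap\overline M)$ embeds in $F/\overline M$. So it has dimension $\ell'\le\ell$ and is killed by a power of $x_1$. Hence $G\cap\overline M$ has a basis $h_1,\dots,h_m$ over $\C[x_1]$ whose matrix with respect to (\ref{eq:basis}) has determinant $x_1^{\ell'}$. Consider the form
\[
\Omega(h_1,\dots,h_m)=\sum_{i=1}^m(-1)^{i-1}h_i\,dh_1\wedge\dots\wedge\widehat{dh_i}\wedge\dots\wedge dh_m .
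\]
Modulo $dx_1$ it is alternating and $\C[x_1]$-multilinear in the $h_i$. Therefore
\begin{equation}
\label{eq:form}
dx_1\wedge\Omega(h_1,\dots,h_m)=x_1^{\ell'}\,dx_1\wedge\dots\wedge dx_n\wedge d\xi_1\wedge\dots\wedge d\xi_{p-1}.
\end{equation}
Also $\Omega=h_1^m\,d(h_2/h_1)\wedge\dots\wedge d(h_m/h_1)$, so for any function $w$ we have
\[
\Omega(wh_1,\dots,wh_m)=w^m\,\Omega(h_1,\dots,h_m).
\]

Apply (\ref{eq:arc}) to the image of an arc transverse to $E$ at a general point. It shows that each $h_i$ vanishes to order at least $a$ along $E$. Taking for $w$ the $a$-th power of a local equation of $E$, we see that the pull-back of the left side of (\ref{eq:form}) vanishes to order at least $ma$ along $E$. The pull-back of the right side vanishes to order $\ell'b+\ord_ER$. Since $\ord_E(g)\ge\ell b\ge\ell'b$, Step~1 follows.

\medskip
{\em Step 2. The Koszul complex.}

The fibre of $\widetilde\Pi\to S$ over $0$ has dimension at most $m-1$. So $m$ general linear combinations $\phi_1,\dots,\phi_m$ of the generators of $M$, viewed as sections of $\OO(B)$, have no common zero on it. After shrinking $S$ they have no common zero on $\widetilde\Pi$. In particular the vectors $\phi_i(x)$ span $\C^p$ for each $x\in S\setminus\{0\}$. Hence the submodule $M'\subseteq M$ that they generate has finite colength in $F$.

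The Koszul complex of these sections, twisted by $K+mB$, is an exact sequence
\[
0\to C_m\to\dots\to C_1\to C_0\to0,\qquad C_i=\Lambda^i\C^m\otimes\OO(K+(m-i)B).
\]
The divisor $B$ is base point free, and on the generic fibre $\PP^{p-1}$ over $S$ it is the hyperplane class. As $S$ is affine, Theorem~\ref{thm:kv} shows that $C_i$ has no higher cohomology for $i<m$. The same theorem applied to $\mu$, together with $\mu_*\OO(K)=\OO(K_\Pi)$, gives $H^{m-1}(C_m)=H^{m-1}(\Pi,\OO(K_\Pi))$. This group is zero because $m-1>p-1$. Thus $H^{i-1}(C_i)=0$ for $2\le i\le m$, and it follows that $H^0(C_1)\to H^0(C_0)$ is surjective.

\medskip
{\em Step 3. Conclusion.}

We have
\[
K+mB=R-mD+(n-1)H,\qquad K+(m-1)B\le R+(n-2)H.
\]
Let $g\in\M^\ell$ be a polynomial and $\psi$ a monomial of degree $n-1$ in $\xi$. By Step~1, $g\psi$ is a section of $C_0$. By Step~2, $g\psi=\sum_i(\xi\cdot\phi_i)\psi_i$, where the $\psi_i$ are sections of $\OO(R+(n-2)H)$. Since $R$ is effective and exceptional, the $\psi_i$ are forms of degree $n-2$ in $\xi$ with coefficients regular on $S$.

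This says that $g$ annihilates $\Sym^{n-1}(F/M')$. The module $M'$ has $n+p-1$ generators, so Theorem~\ref{thm:en} gives $gF\subseteq M'\subseteq M$.
\end{lproof}

\begin{lproof}{of Theorem~\ref{thm:compare}}
We may assume that $\bt(f)$ is finite. Then $\tau(f)$ is finite, and so $I=I(f)$ has finite colength. By the descending chain condition there is a finite set $\Gamma$ of non-constant arcs such that
\[
\overline I=\{g\in\OO_n:\ g\circ\gamma\in\gamma^*I\text{ for all }\gamma\in\Gamma\}.
\]

Let $\gamma\in\Gamma$ have order $b$ and let $f\circ\gamma$ have order $a$. Write $z\gamma'(z)=z^be_1(z)$. Then $e_1(0)\ne0$, so $e_1$ extends to a basis $e_1,\dots,e_n$ of $\OO_1^n$. With $df$ evaluated along $\gamma$ we have
\[
df(z^be_1)=z\,(f\circ\gamma)'\in z^a\OO_1^p.
\]
Choose a direct summand $L_\gamma$ of $\OO_1^p$ of rank $n-1$ that contains $df(e_2),\dots,df(e_n)$. Then
\begin{equation}
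\label{eq:L}
\gamma^*T\KK f=z^b\,df(\OO_1^n)+z^a\OO_1^p\subseteq L_\gamma+z^a\OO_1^p.
\end{equation}

Choose a subspace $\Lambda\subseteq\C^p$ of dimension $p-n+1$ complementary to $L_\gamma(0)$ for every $\gamma\in\Gamma$. Then $\OO_1^p=L_\gamma\oplus(\OO_1\otimes\Lambda)$. If $h\in\OO_n\otimes\Lambda$ lies in $\overline{T\KK f}$, then (\ref{eq:L}) shows that $h\circ\gamma\in z^a\OO_1\otimes\Lambda=\gamma^*I\otimes\Lambda$ for each $\gamma\in\Gamma$. Hence
\[
(\OO_n\otimes\Lambda)\cap\overline{T\KK f}\subseteq\overline I\otimes\Lambda .
\]
As $\overline{T\KK f}\subseteq\M\theta(f)$, it follows that
\[
\dim\theta(f)/\overline{T\KK f}\ \ge\ p+\dim(\M/\overline I)\otimes\Lambda\ =\ p+(p-n+1)(\bd(f)-1).
\]
Finally, $\hT f$ is spanned over $\C$ by $\overline{T\KK f}$ and the $n$ partial derivatives of $f$. Subtracting $n$ gives the result.
\end{lproof}

The next proposition is the form of the idealistic Bertini theorem that we need. It is stated in enough generality to serve in Section~\ref{sec:appl} as well.

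\begin{proposition}
\label{prop:bertini}
Let $X$ and $Y$ be smooth irreducible complex algebraic varieties. Let $\sigma:Y\to X$ and $f:X\times Y\to\C^p$ be morphisms with $f(\sigma(u),u)=0$, and write $f_u$ for the germ of $f(\cdot,u)$ at $\sigma(u)$. Then for all $u$ in a dense Zariski open subset of $Y$, the derivative of $f$ in any direction in $T_uY$ has its germ at $\sigma(u)$ in $\hT f_u$.
\end{proposition}
\begin{proof}
We may assume that $f\ne0$. After shrinking $X$ and $Y$ we have \'etale coordinates $x_i$ on $X$ and $u_j$ on $Y$. Replace $x_i$ by $x_i-x_i(\sigma(u))$. This alters $\partial f/\partial u_j$ only by an element of $tf_u(\theta_n)$. So it is enough to show that in the new coordinates $\partial f/\partial u_j$ lies in $\overline{T\KK f_u}$.

On $\Pi=X\times Y\times\PP^{p-1}$ consider the ideal sheaf generated by all the $f_k$ and all the $x_l\,\xi\cdot\partial f/\partial x_i$. For fixed $u$ and near $\sigma(u)$ it is generated by the $\xi\cdot g$ with $g\in T\KK f_u$. Take a projective birational morphism $\widetilde\Pi\to\Pi$, with $\widetilde\Pi$ smooth, under which the ideal becomes $\OO(-D)$. Shrink $Y$ so that every component of $D$ dominates $Y$.

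Let $E$ be a component of $D$, of multiplicity $a$. At a general point of $E$ the map $E\to Y$ is a submersion. So near that point $\partial/\partial u_j$ lifts to a holomorphic vector field $\eta$ on $\widetilde\Pi$ tangent to $E$. Such a field does not lower the order of vanishing of any function along $E$. In an affine chart of $\PP^{p-1}$ the chain rule gives
\[
\xi\cdot\frac{\partial f}{\partial u_j}=\eta(\xi\cdot f)-\sum_k\eta(\xi_k)f_k-\sum_i\eta(x_i)\,\xi\cdot\frac{\partial f}{\partial x_i}.
\]
The $f_k$ have order at least $a$ along $E$, so the first two terms on the right do too. The same is true of the last, since $\ord_E\eta(x_i)\ge\ord_Ex_i$.

Hence $\xi\cdot\partial f/\partial u_j$ lies locally in $\OO(-D)$ on all of $\widetilde\Pi$. Every arc in $\Pi$ lifts to $\widetilde\Pi$ after a substitution $z\mapsto z^e$. Applying this to arcs along which $u$ is constant, we obtain (\ref{eq:arc}) with $h=\partial f/\partial u_j$ and $M=T\KK f_u$.
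\end{proof}

\begin{lproof}{of Theorem~\ref{thm:codim}}
Put $r=t+n$. Let $Z\subseteq J^r(n,p)$ be the set of polynomial maps with $\bt\ge t$; it is the preimage of the set in the theorem. Let $Y$ be an irreducible component of its Zariski closure. Then $Z$ meets every dense Zariski open subset of $Y$. Let ${\cal P}$ be the space of all polynomial maps $\C^n\to\C^p$ of degree at most $r$, so that $\dim{\cal P}=\dim J^r(n,p)+p$. We must show that
\begin{equation}
\label{eq:goal}
\dim{\cal P}-\dim Y\ge t+n.
\end{equation}

For any germ $f$ the space ${\cal P}$ maps onto $\theta(f)/(\hT f+\M^{r+1}\theta(f))$. By Nakayama's Lemma, therefore,
\begin{equation}
\label{eq:nak}
\dim{\cal P}/({\cal P}\cap\hT f)\ge\min\{\bt(f),r+1\}.
\end{equation}
Apply Proposition~\ref{prop:bertini} to the tautological family over the smooth part of $Y$. It gives a dense open set $Y^\circ$ such that $T_fY\subseteq{\cal P}\cap\hT f$ for $f\in Y^\circ$. If some $f\in Y^\circ$ has $\bt(f)=\infty$, then (\ref{eq:nak}) gives (\ref{eq:goal}).

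Otherwise $\tau$ is finite on $Y^\circ$, by Corollary~\ref{cor:det}. Consider the translation map
\[
\Psi:Y^\circ\times\C^n\to{\cal P},\qquad\Psi(f,a)(x)=f(x-a).
\]
No member of $Y$ is a submersion at $0$, since this is a closed condition that holds on $Z$. So if $\Psi(g,a)=\Psi(f,0)$, then $-a$ is a zero of $f$ at which $f$ is not a submersion. As $\tau(f)$ is finite, $(f,0)$ is isolated in its fibre. Thus $\Psi$ is generically finite onto its image, and so is an immersion on a dense open set. This set is invariant under translation in $a$, because $\Psi$ is equivariant.

We can therefore choose $f\in Z\cap Y^\circ$ such that $\Psi$ is an immersion at $(f,0)$. The image of its differential is spanned by $T_fY$ and the partial derivatives of $f$, so it lies in ${\cal P}\cap\hT f$. It has dimension $\dim Y+n$, and (\ref{eq:nak}) again gives (\ref{eq:goal}).
\end{lproof}

\section{An application to generic projections}
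\label{sec:appl}
Let $X\subseteq\PP^r$ be a smooth irreducible complex projective variety of dimension $n\ge1$, and let $V$ be the space of linear forms on $\PP^r$. For $n\le p\le r$, a general element of $V^{p+1}$ defines a finite morphism $\pi:X\to\PP^p$, called a {\em generic projection}.

We first show that $\pi$ satisfies the inequality of Corollary~\ref{cor:families}. Only linear perturbations of $\pi$ are available. The use of a module structure to pass from these to all perturbations is Mather's idea \cite{mathergp}, and it is also used in \cite{be}.

\begin{theorem}
\label{thm:proj}
Every fibre of a generic projection $\pi:X\to\PP^p$ satisfies
\[
\sum_{x\in\pi^{-1}(y)}\bt(\pi,x)\le p.
\]
\end{theorem}
\begin{proof}
Let $l=(l_1,\dots,l_p)\in V^p$ vanish at $x\in X$. Write $\bt(l,x)$ for the value of $\bt$ on the germ of $l/l_0$ at $x$, where $l_0\in V$ and $l_0(x)\ne0$. By contact invariance this does not depend on $l_0$. Let $Z_m\subseteq V^p\times X^m$ be the set of $(l,x_1,\dots,x_m)$ such that the $x_i$ are distinct isolated zeros of $l$ on $X$ and $\sum\bt(l,x_i)>p$.

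A projection that violates the inequality does so already on a set of at most $p+1$ points of one fibre. It therefore has the form $g\cdot(l_0,l)$, with $g\in GL_{p+1}$ and $(l,x_1,\dots,x_m)\in Z_m$ for some $m\le p+1$. Suppose that such projections are Zariski dense in $V^{p+1}$. Then for some $m$ and some irreducible component $Y$ of the closure of $Z_m$, the map
\[
\Theta:GL_{p+1}\times V\times Y\to V^{p+1},\qquad(g,l_0,l,x_1,\dots,x_m)\mapsto g\cdot(l_0,l),
\]
is dominant.

By generic smoothness and equivariance we can fix $l_0$, and replace $Y$ by a smooth dense open subset, so that $\Theta$ is a submersion at $(1,l_0,u)$ and $l_0(x_i)\ne0$ for all $u=(l,x_1,\dots,x_m)\in Y$. Let $X_0=X\setminus\{l_0=0\}$. Apply Proposition~\ref{prop:bertini} to the family $l/l_0$ on $X_0\times Y$, once for each of the sections $x_i$. Choose $u\in Z_m$ in the intersection of the resulting open sets. Let $f=l/l_0$ be the corresponding map and $f^{(i)}$ its germ at $x_i$, and put
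\[
Q=\bigoplus_{i=1}^m\theta(f^{(i)})/\hT f^{(i)}.
\]
Each summand has finite length, because $x_i$ is an isolated zero. The $x_i$ are distinct, so $\C[X_0]^p$ maps onto $Q$. Also $\dim Q>p$, since $u\in Z_m$.

Consider the last $p$ components of the differential of $\Theta$. Its surjectivity shows that each $\lambda\in V^p$ can be written as
\[
\lambda=l_0a+Cl+\dot l,
\]
where $a\in\C^p$, $C$ is a constant matrix and $\dot l$ comes from a vector in $T_uY$. Divide by $l_0$. The term $Cf$ is zero in $Q$, and so is $\dot l/l_0$, by the choice of $u$. Hence $\lambda/l_0$ is equal in $Q$ to the constant vector $a$.

It follows that the image $Q_0$ of the constant vectors in $Q$ is stable under multiplication by all the functions $v/l_0$ with $v\in V$. These functions generate the algebra $\C[X_0]$. So $Q_0$ contains the image of $\C[X_0]^p$, that is, $Q_0=Q$. This gives $\dim Q\le p$, a contradiction.
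\end{proof}

Recall that a subscheme $Z\subset\PP^r$ has $\reg Z\le k$ if $H^i({\cal I}_Z(k-i))=0$ for all $i>0$. For finite $Z$ and $k\ge1$ this means that the forms of degree $k-1$ map onto $H^0(\OO_Z(k-1))$. The following theorem contains the conjecture of Beheshti and Eisenbud.

\begin{theorem}
\label{thm:be}
Let $\pi:X\to\PP^{n+c}$ be a generic projection, with $c\ge1$. Let $Z$ be any non-empty scheme-theoretic fibre, and let $\overline Z\subseteq Z$ be defined by the integral closure of the ideal of $Z$ in $\OO_X$. Then
\[
\reg Z\ \le\ \deg\overline Z\ \le\ \frac nc+1.
\]
More precisely, if $Z$ has $m$ distinct points, then $(c+1)\deg\overline Z\le n+c+m$.
\end{theorem}
\begin{proof}
Let $x_1,\dots,x_m$ be the points of $Z$ and put $k_i=\bd(\pi,x_i)$. Then $k=\sum k_i$ is the degree of $\overline Z$. Theorems~\ref{thm:compare} and \ref{thm:proj} give
\[
(c+1)k-m\le\sum_i\bt(\pi,x_i)\le n+c.
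\]
Since $m\le k$, we obtain $ck\le n+c$.

By Corollary~\ref{cor:det}(i), the $k_i$-th power of the maximal ideal of $\OO_{Z,x_i}$ is zero. So the forms of degree $k_i-1$ map onto $\OO_{Z,x_i}$. Fix $i$, and for $j\ne i$ choose a linear form $v_j$ that vanishes at $x_j$ but not at $x_i$. The product $\prod_{j\ne i}v_j^{k_j}$ is a unit in $\OO_{Z,x_i}$ and is zero in the other local rings of $Z$. Its multiples by forms of degree $k_i-1$ have degree $k-1$, and they give every section of $\OO_Z(k-1)$ supported at $x_i$. Hence $\reg Z\le k$.
\end{proof}

Thus the classical bound $n/c+1$ on the length of a fibre, which is false for $Z$ itself when $n$ is large, is always true for $\overline Z$.

The conjecture has an equivalent algebraic form. Let $A$ be the homogeneous coordinate ring of $X$, with irrelevant ideal $A_+$, and let $J$ be generated by linear forms that define a finite morphism on $X$. Eisenbud and Harris \cite{eh} show that the least $\varepsilon$ with $A_+^{t+\varepsilon}\subseteq J^t$ for all large $t$ is one less than the greatest regularity of a fibre. Hence:

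\begin{corollary}
If $J\subseteq A$ is generated by $n+c+1$ general linear forms, with $1\le c\le r-n$, then $A_+^{\,t+\lfloor n/c\rfloor}\subseteq J^t$ for all large $t$.
\end{corollary}

One motive for studying the fibres is the conjecture of Eisenbud and Goto \cite{eg}. For smooth non-degenerate $X$ of degree $d$ and codimension $e$ it predicts $\reg X\le d-e+1$. Lazarsfeld's construction \cite{laz}, in the form used by Kwak \cite{kwak}, now gives this bound in every dimension up to an explicit constant depending only on $n$.

\begin{corollary}
\label{cor:eg}
If $X$ is non-degenerate, of degree $d$ and codimension $e\ge1$, then
\[
\reg X\le d-e+1+\sum_{j=3}^n(j-2)\binom{n+j-1}{j}.
\]
\end{corollary}
\begin{proof}
Write $V=W\oplus V_1$, where $W$ defines a generic projection $\pi$ to $\PP^{n+1}$ and $\dim V_1=e-1$. A generic projection to $\PP^{2n+1}$ is an embedding, so there is $U\subseteq V_1$ of dimension at most $n$ such that $W\oplus U$ embeds $X$. Put $V_0=\C$ and $V_j=\Sym^jU$ for $2\le j\le n$. The proof of Theorem~\ref{thm:be} shows that the fibres of $\pi$ have regularity at most $n+1$ in this embedding too. By Nakayama's Lemma we get an exact sequence on $\PP^{n+1}$,
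\[
0\to\EE\to\FF\to\pi_*\OO_X\to0,\qquad\FF=\bigoplus_{j=0}^nV_j\otimes\OO(-j).
\]

The rest is Lazarsfeld's argument. Since $\pi_*\OO_X$ is Cohen--Macaulay of codimension one, $\EE$ is locally free. It has rank $\rho=1+\sum_{j\ge1}\dim V_j$ and degree $-d-\sum_jj\dim V_j$. We have $H^i(\EE(1-i))=0$ for $0\le i\le n$: for $i=0$ by non-degeneracy, for $i=1$ by connectedness, and for $i\ge2$ by Kodaira vanishing on $X$. By Serre duality $\EE^*$ is $(-2)$-regular. In characteristic zero it follows that $\Lambda^{\rho-1}\EE^*$ is $(2-2\rho)$-regular. So $\EE\cong\Lambda^{\rho-1}\EE^*\otimes\det\EE$ is $k$-regular, where
\[
k=d+\sum_{j=1}^n(j-2)\dim V_j .
\]
The exact sequence now shows that the forms of degree $k-1$ map onto $H^0(\OO_X(k-1))$ and that $H^i(\OO_X(k-1-i))=0$ for $i>0$. Thus $\reg X\le k$, and $k$ is at most the stated bound.
\end{proof}

\begin{remarks}
\begin{enumerate}
\item Corollary~\ref{cor:eg} does not prove the Eisenbud--Goto conjecture for smooth varieties, and for small $n$ the constants of \cite{kwak} are better. Any uniform bound on the lengths of the fibres would give some constant by the same argument. What Theorem~\ref{thm:be} adds is that forms of degree at most $n$ suffice.
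\item Let $k_1,\dots,k_m$ be the values of $\bd$ at the points of a fibre of a generic map or generic projection, with $p=n+c$. We have shown that $\sum_i\big((c+1)k_i-1\big)\le p$. This is exactly the condition for the existence of a stable multigerm of corank at most $1$ with multiplicities $k_1,\dots,k_m$. So the lists $(k_1,\dots,k_m)$ that occur generically in arbitrary corank are those that already occur for corank $1$ stable maps.
\end{enumerate}
\end{remarks}

\end{document}
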